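\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\adj}{adj}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Mixing for progressions in quasirandom groups]{Sharp mixing for three-term progressions, and mixing for progressions of every length in $\SL_d(\F_q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $G$ is a $D$-quasirandom group and $A,B,C\subset G$, then the number of progressions $(x,xy,xy^2)$ in $A\times B\times C$ is within $\sqrt{|G||A||B||C|/(D-1)}$ of $|A||B||C|/|G|$. This inequality is asymptotically sharp. The best previous error term was $O(|G|^2/D^{1/8})$. For the alternating group $A_n$, we show that the largest possible error has order $|A_n|^2/n$. We also prove that progressions of any fixed length mix in $\SL_d(\F_q)$ with a power-saving error term, as conjectured by Tao.
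\end{abstract}

\maketitle

\section{Introduction}

A finite group $G$ is \textit{$D$-quasirandom} if each of its nontrivial irreducible representations has degree at least $D$. Gowers~\cite{G} proved that in such a group the number of triples $(x,y,xy)$ in $A\times B\times C$ differs from $|A||B||C|/|G|$ by $O(\sqrt{|G||A||B||C|/D})$. He asked whether progressions mix as well.

Write $r_G(A,B,C)$ for the number of pairs $(x,y)\in G^2$ with $(x,xy,xy^2)\in A\times B\times C$, and consider the normalized error
\[
\mathcal E=\frac{1}{|G|^2}\left|r_G(A,B,C)-\frac{|A||B||C|}{|G|}\right|.
\]
Tao~\cite{T} showed that $\mathcal E\ll_d q^{-\min(d-1,2)/8}$ when $G=\SL_d(\F_q)$. Peluse~\cite{P} proved that $\mathcal E\ll(\sum_{\rho\neq1}1/d_\rho)^{1/8}$ in every finite group, where $d_\rho$ is the degree of the irreducible representation $\rho$. She deduced that $\mathcal E\ll D^{-1/24}$ in simple groups and that $\mathcal E\ll n^{-1/8}$ in $A_n$. Bhangale, Harsha, and Roy~\cite{BHR} refined her argument to get $\mathcal E\ll D^{-1/8}$ in all $D$-quasirandom groups, which is the best general bound that we know of.

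Our first result is the full analogue of Gowers's inequality.

\begin{theorem}\label{main}
Let $G$ be a $D$-quasirandom group with $D\geq2$, and let $A,B,C\subset G$. Then
\begin{equation}\label{bd}
\left|r_G(A,B,C)-\frac{|A||B||C|}{|G|}\right|\leq\sqrt{\frac{|G||A||B||C|}{D-1}}.
\end{equation}
\end{theorem}

In particular, the exponent $1/8$ in the bounds of~\cite{P} and~\cite{BHR} can be replaced by $1/2$. Neither the exponent nor the constant in~\eqref{bd} can be improved. Indeed, if $G=A_n$, $D=n-1$, and $A=B=C=A_{n-1}$, then the two sides are $(1-1/n)|A|^2$ and $\sqrt{n/(n-2)}\,|A|^2$.

The sets in this example are sparse, so one can still ask for the best bound on $\mathcal E$ that ignores the sizes of the sets. We determine it for the alternating groups.

\begin{theorem}\label{alt}
For all $A,B,C\subset A_n$,
\[
r_{A_n}(A,B,C)=\frac{|A||B||C|}{|A_n|}+O\left(\frac{|A_n|^2}{n}\right).
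\]
There are sets for which the error is $(1/4+o(1))|A_n|^2/n$.
\end{theorem}

Tao's result for $\SL_d(\F_q)$ holds for most individual common differences, and he conjectured in~\cite{T} that it extends, with some power saving, to progressions of any length. He obtained a partial result for four-term progressions in $\SL_2(\F_q)$, in which the common difference is required to be diagonalizable over $\F_q$ and the error is $o(1)$. We prove the conjecture in full.

\begin{theorem}\label{long}
For all $d\geq2$ and $k\geq3$, there is a $c=c(d,k)>0$ such that the following holds. If $G=\SL_d(\F_q)$ and $f_0,\dots,f_{k-1}:G\to\C$ are bounded by $1$, then
\[
\E_{g\in G}\left|\E_{x\in G}\prod_{i=0}^{k-1}f_i(xg^i)-\prod_{i=0}^{k-1}\E_{x\in G}f_i(x)\right|\ll_{d,k}q^{-c}.
\]
\end{theorem}

The exponent $c(d,k)$ is effective but very small. We leave two questions open. One is whether progressions of length at least four mix in all quasirandom groups. The other is the best exponent $\theta$ for which $\mathcal E\ll D^{-\theta}$ holds in all groups. By Theorems~\ref{main} and~\ref{alt}, it lies in $[1/2,1]$.

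Section~\ref{not} collects the background that we need, and Section~\ref{three} contains the proofs of Theorems~\ref{main} and~\ref{alt}. In Section~\ref{poly}, we show that a function on $\SL_d(\F_q)$ that behaves like a polynomial on many cosets of tori is constant on a dense set. Theorem~\ref{long} is deduced from this in Section~\ref{ded}.

\section{Notation and preliminaries}\label{not}

Averages $\E$, probabilities $\PP$, densities of sets, inner products, and $L^p$-norms on a finite set are taken with respect to the uniform probability measure. We write $\hat G$ for the set of irreducible unitary representations of $G$ and $\cC$ for complex conjugation. If $G$ is $D$-quasirandom and $f:G\to\C$ has mean zero, then~\cite{BNP}
\begin{equation}\label{bnp}
\E_a|\E_xf(x)\overline{f(xa)}|\leq D^{-1/2}\|f\|_2^2,
\end{equation}
and the same holds with $ax$ in place of $xa$. The rest of this section is needed only for Theorem~\ref{long}.

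\subsection*{Box norms}
Let $\bH=(H_1,\dots,H_s)$ be a list of subgroups of a finite abelian group that acts on a finite set $X$. We write $h\in\bH$ for $h\in H_1\times\dots\times H_s$, and set $h^\omega=\prod_ih_i^{\omega_i}$ for $\omega\in\{0,1\}^s$. For $F:X\to\C$, put
\[
\Delta_hF(x)=\prod_\omega\cC^{|\omega|}F(h^\omega x),\qquad\|F\|_{\bH}^{2^s}=\E_{x\in X}\E_{h\in\bH}\Delta_hF(x).
\]
The list of $s$ copies of $H$ is denoted by $H^{[s]}$, and its norm by $\|\cdot\|_{U^s(H)}$.

We use the following standard facts. The quantity $\|\cdot\|_\bH$ is a seminorm. It is invariant under the action, does not depend on the order of the list, and can only increase when some $H_i$ is replaced by a subgroup. If $\bJ$ has length $r$, then
\begin{equation}\label{rec}
\|F\|_{\bH,\bJ}^{2^{s+r}}=\E_{h\in\bJ}\|\Delta_hF\|_\bH^{2^s}.
\end{equation}
Finally, suppose that $b(h_1,\dots,h_r)$ is a product of $1$-bounded functions, each independent of some $h_i$. Then $r$ applications of Cauchy--Schwarz give
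\begin{equation}\label{box}
|\E_hF(h)b(h)|^{2^r}\leq\E_{(h_{i,j})}\prod_{\omega\in\{0,1\}^r}\cC^{|\omega|}F(h(\omega)),
\end{equation}
where $h(\omega)=(h_{1,\omega_1},\dots,h_{r,\omega_r})$.

Let $\cA(\bH)$ be the convex hull of the dual functions
\[
x\mapsto\E_{h\in\bH}\prod_{\omega\neq0}F_\omega(h^\omega x),\qquad\|F_\omega\|_\infty\leq1.
\]
The Gowers--Cauchy--Schwarz inequality gives
\begin{equation}\label{gcs}
|\langle F,W\rangle|\leq\|F\|_\bH\qquad\text{for all }W\in\cA(\bH).
\end{equation}
The set $\cA(\bH)$ lies in $\cA(\bH,\bJ)$ and contains every $1$-bounded function that is invariant under some $H_i$. It is closed under conjugation and under composition with permutations of $X$ that commute with the action. It is also closed under products, because the product of two dual functions can be written as
\[
\E_{h'\in\bH}\E_{h\in\bH}\prod_{\omega\neq0}F_\omega(h^\omega x)F'_\omega((h')^\omega h^\omega x).
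\]

\subsection*{The group $\SL_d(\F_q)$}
Let $G=\SL_d(\F_q)$. Implied constants may depend on $d$, and we may assume that $q$ is sufficiently big. The group $G$ is $\gg q$-quasirandom~\cite{LaS}. Gluck~\cite{Gl} proved that $|\chi(g)|\ll q^{-1/2}\chi(1)$ for every nontrivial irreducible character $\chi$ and every noncentral $g\in G$. Hence, if $\gamma$ is a random element of $G$ whose law is invariant under conjugation and which is central with probability $O(1/q)$, then Schur's lemma gives
\begin{equation}\label{gluck}
\E_{x}\E_\gamma f(x)\overline{f(x\gamma)}=|\E f|^2+O(q^{-1/2}\|f\|_2^2).
\end{equation}

Call $g\in G$ \textit{regular} if its eigenvalues are distinct. All but a proportion $O(1/q)$ of $G$ is regular (see~\cite{T}). For regular $g$, the algebra $K=\F_q[g]$ is a product of fields and has dimension $d$. We call $T=K\cap G$ a \textit{torus}. The space of row vectors is a free $K$-module of rank one, the map $\det:K^\times\to\F_q^\times$ is onto, and the form $\tr(ab)$ is nondegenerate on $K$. There are $d$ distinct algebra homomorphisms $\alpha_1,\dots,\alpha_d:K\to\F_{q^{d!}}$. Their sum is $\tr$, and their common kernel is zero.

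We have $|T|\geq(q-1)^{d-1}$, and a line through the origin contains at most $d$ points of $T$. Therefore
\begin{equation}\label{sub}
\PP_{t\in T}(t\in V)\ll1/q\qquad\text{for every proper subspace }V\subset K.
\end{equation}

For $f:G\to\C$, we define the seminorm
\[
\|f\|_{T,s}^{2^s}=\E_{x,z\in G}\|t\mapsto f(xtz)\|_{U^s(T)}^{2^s}=\E_{z\in G}\|f\|_{U^s(T^z)}^{2^s},
\]
where $T^z=z^{-1}Tz$. The second expression has the same value whether $T^z$ acts on $G$ from the left or from the right.

\section{Proof of Theorems~\ref{main} and~\ref{alt}}\label{three}

Since $xy^2=(xy)x^{-1}(xy)$, we have
\[
\E_{x,y}f_1(x)f_2(xy)f_3(xy^2)=\E_yf_2(y)\Phi(y),\qquad\Phi(y)=\E_xf_1(x)f_3(yx^{-1}y).
\]
The map $x\mapsto yx^{-1}y$ is a bijection. So, with $f_1=1_A-|A|/|G|$ and $f_3=1_C-|C|/|G|$,
\begin{equation}\label{err}
\mathcal E=|\E_y1_B(y)\Phi(y)|.
\end{equation}

The arguments in~\cite{T}, \cite{P}, and~\cite{BHR} bound $\|\Phi\|_2^2$ by a further application of Cauchy--Schwarz. We instead view $\|\Phi\|_2^2$ as a matrix coefficient of an operator on $L^2(G\times G)$ whose singular values can be computed. Tensor squares are used in a related way by Austin~\cite{A} for the pattern $(g,x,gx,xg)$.

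\begin{proposition}\label{prop}
Suppose that $\|f_1\|_2,\|f_3\|_2\leq1$ and that the Fourier expansions of $f_1$ and $f_3$ involve only representations of degree at least $m$. Then
\[
\|\Phi\|_2^2\leq\sum_{\rho\in\hat G}\frac{p_\rho}{d_\rho}
\]
for some numbers $0\leq p_\rho\leq d_\rho^4/m^2$ with $\sum_\rho p_\rho\leq1$.
\end{proposition}

\begin{proof}
Let $G\times G$ act on $L^2(G\times G)$ by $\pi(a,b)F(u,v)=F(a^{-1}ub,a^{-1}vb)$, and put
\[
F_1(u,v)=\overline{f_1(u^{-1})}f_1(v^{-1}),\qquad F_3(u,v)=f_3(u)\overline{f_3(v)}.
\]
Expanding the square gives $\|\Phi\|_2^2=\langle RF_3,F_1\rangle$, where $R=\E_y\pi(y^{-1},y)$.

On an irreducible constituent $\rho\boxtimes\sigma$ of $\pi$, the operator $R$ acts as $\E_y\rho(y^{-1})\otimes\sigma(y)$. By Schur orthogonality, this is zero when $\sigma\neq\rho$. When $\sigma=\rho$, it is $1/d_\rho$ times the unitary map that swaps the two factors. Let $P_\rho$ be the projection onto the $\rho\boxtimes\rho$-isotypic component. We obtain the stated inequality with $p_\rho=\|P_\rho F_1\|_2\|P_\rho F_3\|_2$, and $\sum_\rho p_\rho\leq1$ by Cauchy--Schwarz.

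If $\chi_\rho$ is the character of $\rho$, then $P_\rho=d_\rho^2\,\E_{a,b}\overline{\chi_\rho(a)\chi_\rho(b)}\pi(a,b)$. Hence
\[
\|P_\rho F_3\|_2^2\leq d_\rho^4\,\E_{a,b}|\langle\pi(a,b)F_3,F_3\rangle|=d_\rho^4\,\E_{a,b}|\E_uf_3(a^{-1}ub)\overline{f_3(u)}|^2.
\]
Under two-sided translation, $L^2(G)$ is a sum of pairwise inequivalent irreducible representations of $G\times G$, one of degree $d_\sigma^2$ for each $\sigma\in\hat G$. Let $f_3^\sigma$ be the components of $f_3$. By Schur orthogonality, the last average equals $\sum_\sigma\|f_3^\sigma\|_2^4/d_\sigma^2\leq m^{-2}$. The same argument applies to $F_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The functions in~\eqref{err} have mean zero, so we may take $m=D$. Separating the trivial representation from the others gives
\[
\|\Phi\|_2^2\leq\left(\frac1{D^2}+\frac1D\right)\|f_1\|_2^2\|f_3\|_2^2\leq\frac{|A||C|}{(D-1)|G|^2}.
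\]
Now apply Cauchy--Schwarz to~\eqref{err}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alt}]
We show that $\|\Phi\|_1\ll1/n$, and may assume that $n$ is sufficiently big. Write
\[
f_1(x)=\sum_{\rho\neq1}d_\rho^{1/2}\tr(M_\rho\rho(x)),\qquad f_3(x)=\sum_{\rho\neq1}d_\rho^{1/2}\tr(N_\rho\rho(x)).
\]
All $M_\rho$ and $N_\rho$ have Hilbert--Schmidt norm at most $1$, and Schur orthogonality gives
\begin{equation}\label{four}
\Phi(y)=\sum_{\rho\neq1}\tr(M_\rho\rho(y)N_\rho\rho(y)).
\end{equation}
The representations of $A_n$ indexed by $(n-1,1)$, $(n-2,2)$, and $(n-2,1,1)$ have degrees $n-1$, $n(n-3)/2$, and $(n-1)(n-2)/2$. All other nontrivial irreducible representations have degree $\gg n^3$, by~\cite{R}. Proposition~\ref{prop} with $m\gg n^3$ shows that the total contribution of these others to~\eqref{four} has squared $L^2$-norm $O(n^{-6}+n^{-3}+n^{-2})$.

Now let $\rho$ be one of the three small representations. Then
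\[
\tr(M_\rho\rho(y)N_\rho\rho(y))=\tr(M_\rho\rho(y))\tr(N_\rho\rho(y))-2\tr\big(L\,(\wedge^2\rho)(y)\big),
\]
where $L$ is the compression of $M_\rho\otimes N_\rho$ to the antisymmetric tensors. The first term has $L^1$-norm at most $1/d_\rho$ by Cauchy--Schwarz.

By the branching rule, $\rho$ restricts to $A_{n-1}$ as a sum of two inequivalent irreducible representations, both realizable over the reals. Every $A_{n-1}$-invariant bilinear form on $\rho$ is therefore symmetric, so $\wedge^2\rho$ has no nonzero $A_{n-1}$-fixed vector. Thus it contains neither the trivial representation nor $(n-1,1)$, and all of its constituents have degree $\gg n^2$. There are $O(1)$ of them, counted with multiplicity, since $\wedge^2\rho\subset(\C^n)^{\otimes4}$. The second term therefore has $L^2$-norm $O(1/n)$. This proves the upper bound.

For the lower bound, take $B=A_n$ and $A=C=\{x:x(1)\leq n/2\}$. Only the representation $(n-1,1)$ then occurs in~\eqref{four}. In a real orthonormal basis, $M_\rho=N_\rho$ is real and $\E_y\rho(y)M_\rho\rho(y)=M_\rho^{\mathsf T}/(n-1)$. Hence $\mathcal E=\|f_1\|_2^2/(n-1)=(1/4+o(1))/n$.
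\end{proof}

\section{Approximate polynomials on $\SL_d(\F_q)$}\label{poly}

From now on, $G=\SL_d(\F_q)$ and $T=K\cap G$ is a torus. Theorem~\ref{long} will follow once we know that $\|f\|_{T,s}$ is small for every bounded $f$ of mean zero. In Section~\ref{ded}, we reduce this to a statement about functions $\xi$ with values in an abelian group that satisfy exact linear relations on many cubes. We prove that statement here, in Proposition~\ref{rigid}.

The idea is as follows. If $\xi$ is polynomial on cosets of tori, then $\xi(xt\tau t'z)$ is polynomial in $t$ and in $t'$, so $\xi(xt^{-1}\tau tz)$ is polynomial in $t$. When $\tau$ is a transvection, these curves come in families indexed by a vector space, in which the point with parameter $t$ is constant along a direction that depends on $t$. This forces $\xi$ to be polynomial along the vector space as well, and the two kinds of structure turn out to be incompatible.

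We use the following convention. Each argument has a parameter $0<\delta\leq1/2$, and a quantity is \textit{large} if it is at least $\delta^{O(1)}$. Implied constants and exponents $c>0$ depend only on $d$ and on the orders of the norms involved. We always assume that $q\geq\delta^{-C}$ for a sufficiently big constant $C$ of this kind, so that terms of size $O(q^{-c})$ are negligible beside large quantities. To prove a bound $O(q^{-c})$, it thus suffices to derive a contradiction from largeness. We often use that if an average of numbers in $[0,1]$ is large, then a large proportion of them are large.

\subsection*{Structured functions}
Let $X$ and $\bH$ be as in Section~\ref{not}, and let $\Sigma$ be a finite abelian group, written additively. For $\xi:X\to\Sigma$ and $E\subset X$, put
\[
\partial_h\xi(x)=\sum_\omega(-1)^{|\omega|}\xi(h^\omega x),\qquad E_h=\{x:h^\omega x\in E\text{ for all }\omega\}.
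\]
Define a function on $X\times\hat\Sigma$ by
\[
[\xi,E](x,\lambda)=1_E(x)\lambda(\xi(x)),
\]
and write $[\xi]=[\xi,X]$. All groups act trivially on $\hat\Sigma$. Then $\Delta_h[\xi,E]=[\partial_h\xi,E_h]$, and
\[
\|[\xi,E]\|_\bH^{2^s}=\PP_{x,h}(x\in E_h\text{ and }\partial_h\xi(x)=0).
\]
Counting such configurations with characters is a device of Gowers~\cite{G1}.

Call a function $F$ on $X\times\hat\Sigma$ \textit{positive} if each $F(x,\cdot)$ is a nonnegative combination of the functions $\lambda\mapsto\lambda(\sigma)$ with $\sigma\in\Sigma$. Write $F\preceq F'$ if $F'-F$ is positive. Positive functions have nonnegative mean, and they are closed under products, conjugation, and translation. So box norms, and more generally averages of products of translates, are monotone on positive functions.

We say that $\xi$ is \textit{$\bH$-structured on $E$} if $\ve[\xi,E]\preceq W$ for some $W\in\cA(\bH)$ and some large $\ve$. This property passes to subsets of $E$. The closure properties of $\cA(\bH)$ give three more rules.
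\begin{itemize}
\item An $H$-invariant function is $(H)$-structured on $X$.
\item If $\xi$ is $\bH$-structured and $\xi'$ is $\bJ$-structured on $E$, then $\pm\xi\pm\xi'$ is $(\bH,\bJ)$-structured on $E$.
\item If $\xi$ is $\bH$-structured on $E$ and $h\in\bJ$, then $\partial_h\xi$ is $\bH$-structured on $E_h$.
\end{itemize}

\begin{lemma}\label{basic}
\textup{(i)} If $\ve$ is large, then $\xi$ is $\bH$-structured on the set of $x$ with $\PP_{h\in\bH}(\partial_h\xi(x)=0)\geq\ve$.

\textup{(ii)} The norm $\|[\xi,E]\|_\bH$ is large if and only if $\xi$ is $\bH$-structured on some subset of $E$ that has large density in $X$.
\end{lemma}

\begin{proof}
For (i), use the dual function $W(x,\lambda)=\E_h\lambda(\xi(x)-\partial_h\xi(x))$. The forward implication in (ii) follows from (i). Conversely, if $E'\subset E$ and $\ve[\xi,E']\preceq W\in\cA(\bH)$, then~\eqref{gcs} gives
\[
\ve|E'|/|X|\leq\langle[\xi,E],W\rangle\leq\|[\xi,E]\|_\bH.\qedhere
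\]
\end{proof}

The next lemma is a concatenation result in the sense of Tao and Ziegler~\cite{TZ}. Other versions with polynomial bounds appear in~\cite{PP}, \cite{K}, and~\cite{KKL}. Write $\bH\bL$ for the list of all the subgroups $H_iL_j$.

\begin{lemma}\label{concat}
If $\|[\xi,E]\|_\bH$ is large and $\xi$ is $\bL$-structured on $E$, then $\|[\xi,E]\|_{\bH\bL}$ is large.
\end{lemma}

\begin{proof}
Let $F=[\xi,E]$, with $\ve F\preceq W\in\cA(\bL)$. First suppose that $\bH=(H)$, and let $\tilde F$ be the average of the $H$-translates of $F$. This function is positive and $H$-invariant, so
\[
\ve\|F\|_H^2=\ve\langle\tilde F,F\rangle\leq\langle\tilde F,W\rangle\leq\|\tilde F\|_\bL=\|\tilde F\|_{H\bL}\leq\|F\|_{H\bL}.
\]
Now apply this case to each $\Delta_hF$ with $h\in\bJ$, and use~\eqref{rec}. We find that if $\|F\|_{H,\bJ}$ is large, then so is $\|F\|_{H\bL,\bJ}$. Doing this for each member of $\bH$ in turn proves the lemma.
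\end{proof}

\subsection*{Additive and multiplicative structure}

\begin{lemma}\label{exp}
Let $\theta:T\to K$ and $E\subset T$. Suppose that $\theta(t)\neq0$ and $\tr(t\theta(t))=0$ for all $t\in E$. Then $\|[\theta,E]\|_{U^s(T)}\ll q^{-c}$.
\end{lemma}

\begin{proof}
Suppose that the norm is large. After relabeling the $\alpha_j$, there is a set $E'\subset E$ of large density on which $\alpha_1(\theta(t))\neq0$ and $\PP_h(\partial_h\theta(t)=0)$ is large. Let $\F=\F_{q^{d!}}$, let the group $T\times\F^\times$ act on itself, and set
\[
\eta_j(t,u)=u\,\alpha_j(t\theta(t))\in\F,\qquad H_j=\{(h,\alpha_j(h)^{-1}):h\in T\}.
\]
The factor $u\alpha_j(t)$ is $H_j$-invariant. So, by Lemma~\ref{basic}(i), $\eta_j$ is $H_j^{[s]}$-structured on $B=E'\times\F^\times$.

On $B$ we have $\eta_1=-\eta_2-\dots-\eta_d$, so $\eta_1$ is also $(H_2^{[s]},\dots,H_d^{[s]})$-structured there. By Lemmas~\ref{basic} and~\ref{concat}, $[\eta_1,B]$ has large norm with respect to a list of groups of the form $H_1H_j$ with $j\neq1$. This remains true when each $H_1H_j$ is replaced by its subgroup $\{(1,\alpha_j(h)/\alpha_1(h)):h\in T\}$.

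However, the derivative of $\eta_1$ along elements $(1,m_1),\dots,(1,m_r)$ is $\eta_1\prod_i(1-m_i)$. On $B$, this vanishes only if some $m_i=1$. That has probability $O(1/q)$ by~\eqref{sub}, a contradiction.
\end{proof}

Call $\xi:T\times K\to\Sigma$ \textit{ruled} if $\xi(t,a+ut)=\xi(t,a)$ for all $u\in\F_q$. We let $T$ act on the first coordinate by multiplication and $K$ act on the second by addition.

\begin{lemma}\label{ruled}
If $\xi$ is ruled and $\|[\xi]\|_{U^s(T)}$ is large, then $\|[\xi]\|_{U^1(K)}$ is large.
\end{lemma}

\begin{proof}
Let $\ve=\frac12\|[\xi]\|_{U^s(T)}^{2^s}$, and let $E$ be the set of $(t,a)$ for which $\PP_{h\in T^s}(\partial_h\xi(t,a)=0)\geq\ve$. Then $E$ has density at least $\ve$, and $\xi$ is $T^{[s]}$-structured on $E$.

We first show that $\|[\xi,E]\|_{U^m(K)}$ is large for $m=(2^s-1)^d$. Choose $t\in T$ and tuples $h_1,\dots,h_d\in T^s$ at random, and let
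\[
B=\{a\in K:(t,a)\in E\text{ and }\partial_{h_i}\xi(t,a)=0\text{ for }1\leq i\leq d\}.
\]
The expected density of $B$ is at least $\ve^{d+1}$. For each $i$, the function $\xi(t,\cdot)$ agrees on $B$ with a signed sum of the functions $\xi(th_i^\omega,\cdot)$ with $\omega\neq0$. Since $\xi$ is ruled, $\xi(t,\cdot)$ is $\bL_i$-structured on $B$, where $\bL_i$ is the list of lines $(\F_q\,th_i^\omega)_{\omega\neq0}$. By~\eqref{sub}, with probability $1-O(1/q)$, every choice of one line from each $\bL_i$ spans $K$. When this happens and $B$ has large density, Lemma~\ref{basic} and $d-1$ applications of Lemma~\ref{concat} show that $\|[\xi(t,\cdot),B]\|_{U^m(K)}$ is large. Monotonicity and averaging over $t$ now show that $\|[\xi,E]\|_{U^m(K)}$ is large.

To lower $m$, we use the following claim.

\medskip
\noindent\textit{Claim. If $\xi'$ is ruled and $T^{[s]}$-structured on $E'$, and $\|[\xi',E']\|_{U^2(K)}$ is large, then $\|[\xi',E']\|_{U^1(K)}$ is large.}
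\medskip

For $m\geq2$ and $h\in K^{m-2}$, the function $\partial_h\xi$ is ruled and $T^{[s]}$-structured on $E_h$. So the claim and~\eqref{rec} show that if $\|[\xi,E]\|_{U^m(K)}$ is large, then so is $\|[\xi,E]\|_{U^{m-1}(K)}$. Iterating gives the lemma.

It remains to prove the claim. By monotonicity, we are free to shrink $E'$. By Lemma~\ref{basic}, we may assume that $E'$ has large density and that $\xi'$ is also $(K,K)$-structured on it. After deleting at most half of $E'$, we may further assume that it has large density in each line $\{t\}\times(a+\F_qt)$ that it meets. Let $F=[\xi',E']$ and
\[
\tilde F(t,a,\lambda)=\E_{u\in\F_q}F(t,a+ut,\lambda).
\]
Then $\ve'F\preceq\tilde F$ and $\ve'F\preceq W$ for some large $\ve'$ and some $W\in\cA(K,K)$. Since $\|F\|_{U^s(T)}$ is large by Lemma~\ref{basic}, so is
\[
\E_\lambda\E_{t,a}\E_{h\in T^s}\tilde F(t,a,\lambda)\prod_{\omega\neq0}\cC^{|\omega|}W(th^\omega,a,\lambda).
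\]
For a large proportion of $\lambda$, the inner average has large modulus. Fix such a $\lambda$.

Let $e$ be a nontrivial additive character of $\F_q$, and put
\[
\beta(t,\theta)=\E_a\tilde F(t,a,\lambda)e(\tr(\theta a))\qquad(\theta\in K).
\]
As $W\in\cA(K,K)$, the Fourier coefficients of each $W(t,\cdot,\lambda)$ have absolute sum at most $1$. So $\cC^{|\omega|}W(\cdot,\cdot,\lambda)$ is a convex combination of functions $b(t)e(\tr(\theta(t)a))$ with $|b|\leq1$. It follows that there are maps $\theta_\omega:T\to K$ for which
\[
\eta=\E_{t,h}|\beta(t,\Theta(t,h))|\quad\text{is large, where}\quad\Theta(t,h)=\sum_{\omega\neq0}\theta_\omega(th^\omega).
\]

Let $S_t=\{\theta:|\beta(t,\theta)|\geq\eta/2\}$, so that $\Theta(t,h)\in S_t$ with probability at least $\eta/2$. Parseval's identity gives $|S_t|\leq4/\eta^2$. Since $\tilde F(t,\cdot,\lambda)$ is invariant under $\F_qt$, every $\theta\in S_t$ satisfies $\tr(t\theta)=0$. If we select $\theta(t)\in S_t\setminus\{0\}$ for each $t$ in some set $E_0$, then~\eqref{gcs} and Lemma~\ref{exp} give
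\[
\PP_{t,h}(t\in E_0\text{ and }\Theta(t,h)=\theta(t))\leq\|[\theta,E_0]\|_{U^s(T)}\ll q^{-c}.
\]
At most $4/\eta^2$ selections cover all the sets $S_t\setminus\{0\}$. Hence $0\in S_t$ for a proportion at least $\eta/4$ of $t$. Since $\beta(t,0)=\E_aF(t,a,\lambda)$, we conclude that $\|F\|_{U^1(K)}^2=\E_{t,\lambda}|\E_aF(t,a,\lambda)|^2$ is large.
\end{proof}

\subsection*{Passing to the group}
We extend $\|\cdot\|_{T,s}$ to functions on $G\times\hat\Sigma$ by including an average over $\hat\Sigma$, as above.

\begin{proposition}\label{rigid}
Let $\xi:G\to\Sigma$ and $E\subset G$. If $\|[\xi,E]\|_{T,s}$ is large, then $\xi$ is constant on a subset of $E$ that has large density in $G$.
\end{proposition}

\begin{proof}
By enlarging $\Sigma$ and giving $\xi$ distinct new values off $E$, we may assume that $E=G$.

\textit{Step 1: conjugates of a transvection.} Let $\ve=\frac12\|[\xi]\|_{T,s}^{2^s}$. Call $(x,z)\in G^2$ \textit{good} if $\sum_\omega(-1)^{|\omega|}\xi(xh^\omega z)=0$ for a proportion at least $\ve$ of $h\in T^s$. The good pairs have density at least $\ve$.

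Choose a nonzero row vector $\phi$ at random, then a column vector $v\in\ker\phi$ at random, and put $\tau=1+v\phi$. Given $\phi$, the element $\tau$ is uniform in a subgroup of $G$. Let $b_y(x)$ be the indicator of the event that $(x,x^{-1}y)$ is good. By Cauchy--Schwarz,
\[
\PP_{x,z,\tau}\big((x,\tau z)\text{ and }(x\tau,z)\text{ are good}\big)=\E_{y,x,\tau}b_y(x)b_y(x\tau)\geq\ve^2.
\]
So, with large probability over $(x,z,\tau)$, the set
\[
B=\{(t,t')\in T^2:(xt,\tau t'z)\text{ and }(xt\tau,t'z)\text{ are good}\}
\]
has large density. The function $\Xi(t,t')=\xi(xt\tau t'z)$ is both $(T\times1)^{[s]}$-structured and $(1\times T)^{[s]}$-structured on $B$. By Lemmas~\ref{basic} and~\ref{concat}, $\|[\Xi]\|_{U^m(T\times T)}$ is then large, where $m=s^2$. Replace $T\times T$ by its subgroup $\{(t^{-1},t)\}$, and absorb the base point into $x$ and $z$. This shows that
\begin{equation}\label{curve}
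\E_{x,z,\tau}\big\|[t\mapsto\xi(xt^{-1}\tau tz)]\big\|_{U^m(T)}^{2^m}\quad\text{is large.}
\end{equation}

\textit{Step 2: a ruled family.} Write $xt^{-1}\tau tz=y(1+v_t\phi_t)$, where
\[
y=xz,\qquad v_t=z^{-1}t^{-1}v,\qquad\phi_t=\phi tz.
\]
Here $y$ is uniform and independent of $(z,v,\phi)$. The law of $v\phi$ is invariant under nonzero scalars and under conjugation by $K^\times$, and $\GL_d(\F_q)=K^\times G$. So the law of the curve $(v_t\phi_t)_{t\in T}$ would be the same if $z$ were uniform in $\GL_d(\F_q)$. This law is therefore invariant under the map $X\mapsto gX\adj(g)=\det(g)gXg^{-1}$ for every $g\in\GL_d(\F_q)$.

Choose a nonzero column vector $w$ at random. For a row vector $\psi$, let $g_\psi=1+w\psi$. Then $\det g_\psi=1+\psi w$ and $\adj(g_\psi)=(1+\psi w)-w\psi$. Set
\[
X_t(\psi)=g_\psi v_t\phi_t\adj(g_\psi)=\big(v_t+(\psi v_t)w\big)\big((1+\psi w)\phi_t-(\phi_tw)\psi\big).
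\]
Since $\phi_tv_t=0$, this matrix has square zero, and neither factor on the right changes when a multiple of $\phi_t$ is added to $\psi$. Define
\[
\xi'(t,\psi)=\xi\big(y(1+X_t(\psi))\big).
\]
The matrix $g_\psi$ is invertible with probability $1-1/q$. So~\eqref{curve} and the invariance just noted show that $\|[\xi']\|_{U^m(T)}$ is large with large probability over $(y,z,v,\phi,w)$.

With probability $1-O(1/q)$, the map $a\mapsto\phi az$ is an isomorphism from $K$ to the space of row vectors. It sends $t$ to $\phi_t$, so it identifies $\xi'$ with a ruled function. By Lemma~\ref{ruled}, the event $\xi'(t,\psi)=\xi'(t,\psi')$ has large probability when $t$, $\psi$, and $\psi'$ are also chosen at random.

\textit{Step 3: expansion.} Let $\gamma=(1+X_t(\psi))^{-1}(1+X_t(\psi'))$. After translating $y$, Step 2 says that $\PP(\xi(y)=\xi(y\gamma))$ is large, with $y$ uniform and independent of $\gamma$. Replacing $(z,w,\psi,\psi')$ by $(zg,g^{-1}w,\psi g,\psi'g)$ conjugates $\gamma$ by $g$, so the law of $\gamma$ is invariant under conjugation.

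Both factors of $\gamma$ are unipotent, so $\gamma$ is central only if $X_t(\psi)=X_t(\psi')$. With probability $1-O(1/q)$, the vectors $v_t$ and $w$ are linearly independent, $\psi v_t\neq\psi'v_t$, and $g_\psi$ and $g_{\psi'}$ are invertible. In that case, $X_t(\psi)$ and $X_t(\psi')$ have different images. We may therefore apply~\eqref{gluck} to each level set of $\xi$ and sum, which gives
\[
\PP(\xi(y)=\xi(y\gamma))\leq\max_{\sigma\in\Sigma}\PP_y(\xi(y)=\sigma)+O(q^{-1/2}).\qedhere
\]
\end{proof}

\section{Deduction of Theorem~\ref{long}}\label{ded}

\begin{proposition}\label{unif}
Let $s\geq1$. If $f:G\to\C$ is $1$-bounded, then
\[
\|f\|_{T,s}\leq|\E f|+O(q^{-c}).
\]
\end{proposition}

The proof uses the degree-lowering method of Peluse~\cite{P2}. The two applications of~\eqref{box} below are versions of the dual--difference interchange and the low-rank lemma of Peluse and Prendiville~\cite{PP}. The method applies here because we can form dual functions on the right and take differences on the left.

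\begin{proof}
The case $s=1$ follows from~\eqref{gluck} and~\eqref{sub}. Assume the result for some $s\geq1$. For a conjugate $S$ of $T$, put
\[
Q_S(f)=\E_{x,x'\in G}\big\|t\mapsto f(tx)\overline{f(tx')}\big\|_{U^s(S)}^{2^s}.
\]
Writing $x'=xa$, we see from the induction hypothesis and~\eqref{bnp} that
\begin{equation}\label{Q}
\E_SQ_S(f)=\E_a\big\|x\mapsto f(x)\overline{f(xa)}\big\|_{T,s}^{2^s}\ll q^{-c}
\end{equation}
for every $1$-bounded $f$ of mean zero.

By the triangle inequality, it suffices to treat functions of mean zero. So suppose that $f_0$ is $1$-bounded with mean zero and that $\|f_0\|_{T,s+1}$ is large. Let $\cA_z=\cA((T^z)^{[s+1]})$, where $T^z$ acts on the right. There are $W_z\in\cA_z$ for which $\E_z\langle f_0,W_z\rangle$ is large. After replacing $W_z$ by $(W_z-\E W_z)/2$, we may assume that each $W_z$ has mean zero. Then $f=\E_zW_z$ is $1$-bounded, has mean zero, and has large $L^2$-norm. By~\eqref{gcs},
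\[
\|f\|_2^2=\E_z\langle f,W_z\rangle\leq\|f\|_{T,s+1}.
\]
Hence $\|f\|_{U^{s+1}(S)}$ is large for a large proportion of the conjugates $S$ of $T$, where $S$ now acts on the \textit{left}. We show that $Q_S(f)$ is large for each such $S$, which contradicts~\eqref{Q}.

Let $r=s-1$, and write $\hat S$ additively. For $h\in S^r$ and $x\in G$, choose a character $\xi_h(x)\in\hat S$ that maximizes the modulus of
\[
\E_{t\in S}\Delta_hf(tx)\overline{\xi_h(x)(t)},
\]
making the same choice throughout each coset $Sx$. Let $B_h$ be the set of $x$ where this modulus is at least $\ve$. Let $u_h(x)$ equal the displayed average on $B_h$ and zero elsewhere. Then $u_h(tx)=\xi_h(x)(t)u_h(x)$ for $t\in S$. By~\eqref{rec} and the Fourier expression for the $U^2$-norm, we can choose a large $\ve$ so that
\[
\E_h\langle\Delta_hf,u_h\rangle=\E_h\|u_h\|_2^2
\]
is large.

In the product $\Delta_hf(x)$, expand the factor $f(h_1\cdots h_rx)$ as $\E_zW_z(h_1\cdots h_rx)$. Every other factor is independent of some $h_i$. Applying~\eqref{box} for each $x$ and $z$, followed by H\"older's inequality, we find that $\E_{(h_{i,j})}\E_z|\langle W_z',U\rangle|$ is large. Here
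\[
U=\prod_{\omega\in\{0,1\}^r}\cC^{|\omega|}u_{h(\omega)},
\]
and $W_z'$ is a product of left translates of $W_z$ and $\overline{W_z}$. Left and right translations commute, so $W_z'\in\cA_z$. By~\eqref{gcs}, $\E_{(h_{i,j})}\|U\|_{T,s+1}$ is large.

The function $U$ is $1$-bounded and supported on $B=\bigcap_\omega B_{h(\omega)}$. It satisfies $U(tx)=\zeta(x)(t)U(x)$ for $t\in S$, where $\zeta=\sum_\omega(-1)^{|\omega|}\xi_{h(\omega)}$. Expand $\|U\|_{T,s+1}$ using right actions, replace $x$ by $tx$, and average over $t\in S$. Only the cubes on which the alternating sum of $\zeta$ vanishes survive, so
\[
\|U\|_{T,s+1}\leq\|[\zeta,B]\|_{T,s+1}.
\]
By Proposition~\ref{rigid}, with large probability over $(h_{i,j})$ and $x,x'\in G$, we have $x,x'\in B$ and $\zeta(x)=\zeta(x')$.

Fix $h_{1,1},\dots,h_{r,1}$ so that this probability remains large, and write $h=h(0)$. Then, with large probability over $(h,x,x')$,
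\begin{equation}\label{event}
x,x'\in B_h\qquad\text{and}\qquad\xi_h(x)-\xi_h(x')=\kappa_{x,x'}(h),
\end{equation}
where $\kappa_{x,x'}:S^r\to\hat S$ is a sum of functions that are each independent of some coordinate of $h$. (If $r=0$, then $\kappa_{x,x'}=0$.)

Given $x$ and $x'$, define, for $l,t\in S$,
\[
g_l(t)=f(tx)\overline{f(ltx')},\qquad J(h,l)=\E_{t\in S}\Delta_hg_l(t)\overline{\kappa_{x,x'}(h)(t)}.
\]
When~\eqref{event} holds, $\E_lJ(h,l)\,\xi_h(x')(l)=u_h(x)\overline{u_h(x')}$, which has modulus at least $\ve^2$. Thus $\E_{x,x',l,h}|J(h,l)|^2$ is large.

On the other hand, expand $|J(h,l)|^2$ as an average over $t,t'\in S$. Apart from the two factors that involve $g_l(th_1\cdots h_r)$ and $g_l(t'h_1\cdots h_r)$, the summand is a product of $1$-bounded functions, each independent of some $h_i$. So~\eqref{box} and H\"older's inequality give
\[
\big(\E_h|J(h,l)|^2\big)^{2^r}\leq\|g_l\|_{U^s(S)}^{2^s}.
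\]
The average of the right-hand side over $x$, $x'$, and $l$ is $Q_S(f)$. Hence $Q_S(f)$ is large, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{long}]
By splitting each $f_i$ into its mean and a function of mean zero, we may assume that some $f_j$ has mean zero. Put $F_{i,a}(x)=f_i(x)\overline{f_i(ax)}$ and
\[
\Psi(g)=\Big|\E_x\prod_if_i(xg^i)\Big|^2=\E_{a,x}\prod_iF_{i,a}(xg^i).
\]
It suffices to show that $\E_g\Psi(g)\ll q^{-c}$.

Each regular element lies in exactly one torus. By~\eqref{sub}, at least half of the elements of each torus are regular. Thus $\sum_T|T|\leq2|G|$. Since $0\leq\Psi\leq1$ and the set of tori is closed under conjugation,
\[
\E_g\Psi(g)\leq2\max_T\E_{z\in G}\E_{t\in T}\Psi(z^{-1}tz)+O(1/q).
\]
For a fixed torus $T$, a change of variables in $x$ gives
\[
\E_{z,t}\Psi(z^{-1}tz)=\E_{a,x,z\in G}\E_{u,t\in T}\prod_iF_{i,a}(xut^iz).
\]

Let $T_n=\{t^n:t\in T\}$. For $1$-bounded functions $\varphi_i$ on the abelian group $T$, the usual $k-1$ applications of Cauchy--Schwarz give
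\[
\Big|\E_{u,t}\prod_i\varphi_i(ut^i)\Big|\leq\|\varphi_j\|_{(T_{i-j})_{i\neq j}}.
\]
The group $T$ embeds in a product of $d$ cyclic groups, so each $T_{i-j}$ has index at most $k^d$. As $k\geq3$, we can use~\eqref{rec}, whose summands are nonnegative, to enlarge these subgroups to $T$ one at a time. The norm above is therefore $\ll\|\varphi_j\|_{U^{k-1}(T)}$. By Proposition~\ref{unif} and~\eqref{bnp},
\[
\E_{z,t}\Psi(z^{-1}tz)\ll\E_a\|F_{j,a}\|_{T,k-1}\ll\E_a|\E F_{j,a}|+q^{-c}\ll q^{-c}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} T. Austin, \emph{Quantitative equidistribution for certain quadruples in quasi-random groups}, Combin. Probab. Comput. \textbf{24} (2015).

\bibitem{BNP} L. Babai, N. Nikolov, and L. Pyber, \emph{Product growth and mixing in finite groups}, Proceedings of the Nineteenth Annual ACM--SIAM Symposium on Discrete Algorithms, 2008.

\bibitem{BHR} A. Bhangale, P. Harsha, and S. Roy, \emph{Mixing of 3-term progressions in quasirandom groups}, ITCS 2022, LIPIcs \textbf{215}, 20:1--20:9.

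\bibitem{Gl} D. Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra \textbf{174} (1995), 229--266.

\bibitem{G1} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001), 465--588.

\bibitem{G} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. \textbf{17} (2008), 363--387.

\bibitem{KKL} N. Kravitz, B. Kuca, and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{K} B. Kuca, \emph{Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control}, arXiv:2304.10793.

\bibitem{LaS} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974), 418--443.

\bibitem{P} S. Peluse, \emph{Mixing for three-term progressions in finite simple groups}, Math. Proc. Cambridge Philos. Soc. \textbf{165} (2018), 279--286.

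\bibitem{P2} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. \textbf{168} (2019), 749--774.

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. \textbf{238} (2024).

\bibitem{R} R. Rasala, \emph{On the minimal degrees of characters of $S_n$}, J. Algebra \textbf{45} (1977), 132--181.

\bibitem{T} T. Tao, \emph{Mixing for progressions in nonabelian groups}, Forum Math. Sigma \textbf{1} (2013), e2.

\bibitem{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. (2016), arXiv:1603.07815.

\end{thebibliography}

\end{document}
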